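\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\def\OO{\mathcal{O}}
\def\PP{\mathbb{P}}
\def\AAA{\mathbb{A}}
\def\BBB{\mathbb{B}}
\def\QQ{\mathbb{Q}}
\def\cP{\mathcal{P}}
\def\ord{\operatorname{ord}}
\def\crit{\operatorname{crit}}

\theoremstyle{plain}
\newtheorem{thm}{\indent\sc Theorem}[section]
\newtheorem{lem}[thm]{\indent\sc Lemma}
\newtheorem{cor}[thm]{\indent\sc Corollary}
\newtheorem{prop}[thm]{\indent\sc Proposition}
\newtheorem*{claim}{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{convention}[thm]{\indent\sc Convention}
\newtheorem{defn}[thm]{\indent\sc Definition}
\newtheorem{rmk}[thm]{\indent\sc Remark}

\title{\large\textbf{On Belyi's theorem for non-proper $p$-adic curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which smooth analytic curves over a complete algebraically closed
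field of mixed characteristic admit a map to the projective line with at most
three branch points. Every non-proper curve does, and one branch point is
enough. First we prove that every non-proper curve without boundary is a
branched covering of the affine line, and also of the projective line, branched
over a single point. Next we prove that every smooth affinoid curve, over an
arbitrary complete field of mixed characteristic, is a finite cover of the closed
disc branched only over the origin. This gives the $p$-adic counterparts of a
theorem and of a conjecture of Bishop and Rempe. In the appendix we show that
unbounded ramification cannot be avoided for affine curves.
\end{abstract}

\section*{Introduction}

Let $K$ be an algebraically closed complete extension of $\QQ_p$. By the theorem
of Belyi \cite{Bel}, a smooth projective curve in characteristic $0$ is a cover
of $\PP^1$ branched over at most three points if and only if it can be defined
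over $\overline{\QQ}$. In characteristic $p$ there is no such restriction. Every
smooth projective curve over an algebraically closed field is then a cover of
$\PP^1$ branched over one point (see \cite{Abh} and \cite{Kat}, and \cite{Ked}
for higher dimensions). The reason is that one can modify a function by $p$-th
powers, and these have differential zero.

For non-compact Riemann surfaces, the problem was solved by Bishop and Rempe
\cite{BR}. They proved that every such surface is a branched covering of the
sphere with three branch points. Here being a covering is a strong condition,
which the immersions of Gunning and Narasimhan \cite{GN} do not satisfy in
general. Bishop and Rempe also announced that every non-compact Riemann surface
is a branched covering of the plane with two branch points. They conjectured
that every surface obtained from a compact one by removing finitely many discs is
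a branched covering of the unit disc with at most two branch points. Their
method rests on quasiconformal maps.

We consider the same questions for analytic curves over $K$. To our knowledge
they have not been treated before, and the closest earlier results are the
following. By L\"utkebohmert's Riemann existence theorem \cite{Lut}, a connected
\emph{finite} cover of the affine line branched only over $0$ is a Kummer cover,
as it is over $\mathbb{C}$. Achinger (\cite{Ach}, Proposition 6.6.1) transferred
the modification by $p$-th powers to mixed characteristic. He showed that, over a
discretely valued field, an affinoid space which is \'etale over a polydisc is
also finite \'etale over a polydisc. This requires a trivial cotangent bundle,
so it applies to a general curve only locally. Finally, B\'ezivin, Boussaf and
Escassut \cite{BBE} proved that the derivative of a transcendental meromorphic
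function on $K$ has infinitely many zeros, under a growth condition on the
multiple poles.

We show that non-proper curves over $K$ behave as curves in characteristic $p$
do. Every smooth connected non-proper curve $X$ carries a non-constant analytic
function whose only critical value is $0$. If $X$ has no boundary, this function
can be chosen to be a branched covering of $\AAA^1$ (Theorem \ref{main}), and $X$
is also a branched covering of $\PP^1$ with one branch point (Theorem
\ref{projective}). This applies to affine curves with transcendental moduli, to
the Drinfeld half-plane and to curves of infinite genus. Together with Belyi's
theorem it settles the three-point problem for all smooth curves over $K$
(Corollary \ref{classification}). We also prove that every smooth affinoid curve
is a finite cover of the closed disc branched only over $0$, by a map defined
over the ground field (Theorem \ref{affinoid}). The $p$-adic form of the
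conjecture of Bishop and Rempe follows, with one branch point in place of two and
with finite degree (Corollary \ref{wide}).

The strategy is as follows. For a meromorphic function $g$, a constant $\gamma$
and an analytic function $H$, we form
$$\gamma+(g-\gamma)H^{-N},$$
where $N$ is a high power of $p$. In characteristic $0$ this usually creates new
critical points near the zeros of $H$. It creates none if $H$ vanishes only at
poles of $g$ and at points where $g=\gamma$. Taking $\gamma$ to be a critical
value, we can therefore turn critical points into poles, one at a time. The
required functions $H$ are obstructed by the Picard group, and by the need to
keep $g$ almost unchanged on a given subdomain. We remove both obstructions by
first giving $g$ additional poles, in such a way that every critical point is
close to a pole. Then we pass to the limit along an exhaustion, as in \cite{GN}
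and \cite{BR}.

The paper is organized as follows. In Section 1, we recall facts on curves and
prove some elementary lemmas. In Section 2, we study the operation above and
deduce an approximation theorem for meromorphic functions without critical
points. In Section 3, we construct the coverings of $\AAA^1$ and $\PP^1$. In
Section 4, we treat finite covers of discs. In the appendix, we discuss the
sharpness of the results.

\subsection*{Notations}
\begin{enumerate}
\item $K$ is a complete algebraically closed nonarchimedean field of
characteristic $0$ and residue characteristic $p>0$, with $|p|=1/p$. Its
valuation ring is $\OO_K$.
\item A \emph{curve} is a separated paracompact strictly analytic space in the
sense of Berkovich, of pure dimension $1$, which is smooth in the sense of rigid
geometry. It may have a boundary. Zeros and poles on a curve over $K$ are
$K$-rational points, and $Z(H)$ is the set of zeros of $H$.
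\item $\AAA^1$ and $\PP^1$ are the analytic affine and projective lines, and
$\BBB$ is the closed unit disc with coordinate $t$. The supremum norm on an
affinoid $U$ is written $|\cdot|_U$.
\item The letter $N$ always denotes a power of $p$. Thus $|N|\to0$ as
$N\to\infty$.
\end{enumerate}

\section{Preliminaries}
We begin with standard facts on affinoid curves and their exhaustions. Then we
define the functions and the coverings that we are going to construct.

\subsection{Affinoid curves}
Let $V$ be an affinoid curve. Its boundary $\partial V$ is a finite set, equal to
its Shilov boundary. If $V$ is an affinoid domain in a curve without boundary,
then $V\setminus\partial V$ is its topological interior. A morphism of affinoid
spaces is finite if and only if its relative boundary is empty. For these facts
see \cite{Ber1}, Sections 2.4, 2.5 and 3.1.

A Weierstrass domain in $V$ is a domain $U=\{|h_1|\le1,\dots,|h_r|\le1\}$ with
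$h_i\in\OO(V)$. For every line bundle $L$ on $V$, the image of $\Gamma(V,L)$ is
dense in the Banach space $\Gamma(U,L)$. Connected components of $U$ and
Weierstrass domains in $U$ are again Weierstrass domains in $V$ (\cite{BGR},
Sections 7.2.3 and 7.3.5).

\begin{thm}[\cite{FM}, \cite{LvdP}]\label{exhaustion}
A connected curve $X$ is either the analytification of a projective curve, or
has an admissible covering by affinoid domains $V_1\subset V_2\subset\cdots$,
each of which is a Weierstrass domain in the next.
\end{thm}

We call such a sequence an \emph{exhaustion}. After replacing each $V_k$ by the
component containing a fixed point, we may and do assume that the $V_k$ are
connected. If $X$ has no boundary, we can pass to a subsequence such that
$V_k\cap\partial V_{k+1}=\emptyset$ for all $k$.

\begin{lem}\label{rouche}
Let $L$ be a line bundle on an affinoid curve $V$, and let $s\in\Gamma(V,L)$ have
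$r<\infty$ zeros, counted with multiplicity. Then every section sufficiently
close to $s$ has at most $r$ zeros.
\end{lem}
\begin{proof}
The number of zeros of $s$ is the dimension of $\Gamma(V,L)/\OO(V)s$. Lift a
basis of this quotient to sections $e_1,\dots,e_r$. The map
$$\OO(V)\oplus K^r\longrightarrow\Gamma(V,L),\qquad
(f,\lambda)\longmapsto fs+\sum\lambda_ie_i$$
is surjective. The surjective operators between two Banach spaces form an open
set. So the map stays surjective when $s$ is replaced by a nearby section.
\end{proof}

\begin{defn}
For a nonempty Weierstrass domain $U$ in a connected affinoid curve $V$, put
$$\cP=\cP(V,U):=\{H\in\OO(V):|H-1|_U<1\}.$$
\end{defn}
The set $\cP$ is closed under multiplication, and its elements have no zeros in
$U$.

\begin{lem}\label{peak}
Let $U$ and $V$ be as above.
\begin{enumerate}
\item If $H\in\cP$, then $H^N\to1$ in $\OO(U)$ as $N\to\infty$.
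\item For a finite set $S\subset V(K)\setminus U$, there exists $H\in\cP$ which
vanishes on $S$. If $U\cap\partial V=\emptyset$, we can also require that
$|H|>1$ at every point of $\partial V$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion 1 follows from the inequality
$|H^p-1|_U\le\max\{|p|,|H-1|_U^{p-1}\}\,|H-1|_U$.

Write $U=\{|h_1|\le1,\dots,|h_r|\le1\}$. For $a\in S$ there is an $i$ with
$|h_i(a)|>1$, and then $1-h_i/h_i(a)$ lies in $\cP$ and vanishes at $a$. Let $H$
be the product of these functions.

Suppose that $U\cap\partial V=\emptyset$, so that $\max_i|h_i(\xi)|>1$ for each
$\xi\in\partial V$. The vectors $\lambda\in\OO_K^r$ with
$|\sum\lambda_ih_i(\xi)|<\max_i|h_i(\xi)|$ form the preimage of a proper
subspace over the residue field. The residue field is infinite and $\partial V$
is finite. Hence some $h=\sum\lambda_ih_i$ satisfies $|h|_U\le1$ and $|h|>1$ on
$\partial V$. Choose $\mu\in K$ with $1<|\mu|<\min_{\partial V}|h|$, and multiply
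$H$ by a high power of $1-h/\mu$.
\end{proof}

\subsection{Belyi functions and branched coverings}

\begin{defn}
A \emph{critical point} of a meromorphic function $g$ is a zero of the
meromorphic differential $dg$. In particular, a pole of $g$ is never a critical
point. We write $\crit(g)$ for the number of critical points, counted with
multiplicity, and call $g$ \emph{noncritical} if there are none.

An analytic function $F$ is a \emph{one-point Belyi function} if it vanishes
identically on no component and $1/F$ is noncritical. Equivalently, $F$ is
non-constant on every component and \'etale outside $Z(F)$.
\end{defn}

\begin{convention}
Let $g$ be meromorphic on an affinoid curve $U$, with polar divisor $D$. When we
say that $g'$ is close to $g$ on $U$, we mean that $g'|_U$ lies in the Banach
space $\Gamma(U,\OO(D))$ and is close to $g$ there.
\end{convention}

\begin{lem}\label{open}
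If $g$ is noncritical on an affinoid curve $U$, then every $g'$ sufficiently
close to $g$ on $U$ is noncritical on $U$ and has the same polar divisor there.
In particular, if $F$ is a one-point Belyi function on $U$, so is $uF$ for every
$u\in\OO(U)$ sufficiently close to $1$.
\end{lem}
\begin{proof}
The map $d:\Gamma(U,\OO(D))\to\Gamma(U,\Omega^1(D+D_{\mathrm{red}}))$ is
continuous. Since $K$ has characteristic $0$, a function $g'$ in the source is
noncritical with polar divisor $D$ if and only if $dg'$ has no zero as a section
of $\Omega^1(D+D_{\mathrm{red}})$. Now apply Lemma \ref{rouche} with $r=0$.
\end{proof}

\begin{defn}[cf. \cite{dJ}, \cite{BR}]
A morphism of curves $f:X\to Y$ is a \emph{branched covering} if every point of
$Y$ has an open neighborhood $W$ such that $f^{-1}(W)$ is a disjoint union of
spaces which are finite over $W$. It is \emph{branched only over} a set $T$ if it
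is \'etale outside $f^{-1}(T)$.
\end{defn}
For finite $T$, such an $f$ restricts over $Y\setminus T$ to an \'etale covering
in the sense of de Jong \cite{dJ}.

\begin{lem}\label{covering}
Let $X$ be a curve without boundary with an exhaustion $\{V_k\}$, let
$f:X\to\PP^1$ be a morphism and let $W\subset\PP^1$ be open. Suppose that
$f(\partial V_k)\cap W=\emptyset$ for infinitely many $k$. Then $f^{-1}(W)$ is a
disjoint union of spaces which are finite over $W$.
\end{lem}
\begin{proof}
For such a $k$, put $X_k=V_k\cap f^{-1}(W)$. It is closed in $f^{-1}(W)$ because
$V_k$ is compact, and it is open because it does not meet $\partial V_k$. Let
$W'\subset W$ be an affinoid domain. Then $V_k\times_{\PP^1}W'$ is affinoid. It
lies in the interior of $V_k$, so it has no boundary relative to $W'$ and is
finite over $W'$. Thus $X_k$ is finite over $W$. The $X_k$ increase and cover
$f^{-1}(W)$, and their successive differences give the required decomposition.
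\end{proof}

\section{Removal of critical points}
In this section $V$ is a connected affinoid curve over $K$. First we introduce an
operation which replaces a critical point by a pole. Then we use it to
approximate noncritical functions on a Weierstrass domain by noncritical
functions on $V$.

\subsection{Twisting by $p$-th powers}

\begin{lem}\label{twist}
Let $g$ be a non-constant meromorphic function on $V$, let $\gamma\in K$, and let
$H\in\OO(V)$ be nonzero. Suppose that every zero of $H$ is a pole of $g$ or a
zero of $g-\gamma$. Put
$$g_N:=\gamma+(g-\gamma)H^{-N}.$$
Then the following hold for all sufficiently large $N$.
\begin{enumerate}
\item The poles of $g_N$ are the poles of $g$ and the zeros of $H$.
\item $\crit(g_N)$ is at most the number of critical points of $g$ outside
$Z(H)$, counted with multiplicity.
\item If $g$ is noncritical on a given affinoid domain $A\subset V$, then so is
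$g_N$.
\end{enumerate}
Moreover, if $H\in\cP(V,U)$, then $g_N$ tends to $g$ on $U$.
\end{lem}
We call $g_N$ the \emph{twist of $g$ by $(\gamma,H)$}.

\begin{proof}
Let $\Sigma$ be the finite set consisting of the poles of $g$ and the zeros of
$H$. Assertion 1 follows from
$\ord_a(g_N-\gamma)=\ord_a(g-\gamma)-N\ord_aH$.

Put $E=-\sum_{a\in\Sigma}\ord_a(dg)\,[a]$ and $L=\Omega^1(E)$. Then $dg$ is a
section of $L$, and its zeros as such are the critical points of $g$ outside
$Z(H)$. We have
$$dg_N=H^{-N}(dg-N\eta),\qquad \eta:=(g-\gamma)\frac{dH}{H}.$$
The form $\eta$ is regular outside $\Sigma$. For $a\in\Sigma$, the hypothesis
gives $\ord_a(g-\gamma)\neq0$, and so
$$\ord_a(dg)=\ord_a(g-\gamma)-1\le\ord_a\eta.$$
Therefore $\eta$ is also a section of $L$, and $dg-N\eta\to dg$ in
$\Gamma(V,L)$.

For large $N$ the points of $\Sigma$ are poles of $g_N$, so they are not
critical. Outside $\Sigma$, the critical points of $g_N$ are the zeros of the
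section $dg-N\eta$, with the same multiplicities. Assertions 2 and 3 now follow
from Lemma \ref{rouche}, applied on $V$ and on $A$ respectively. The last
assertion follows from $g_N-g=(g-\gamma)(H^{-N}-1)$ and Lemma \ref{peak}.
\end{proof}

\subsection{A Runge type theorem for noncritical functions}

\begin{prop}\label{runge}
Let $U\subset V$ be a nonempty Weierstrass domain and let
$S\subset V(K)\setminus U$ be finite. Let $g$ be a noncritical meromorphic
function on $U$. Then there exist a noncritical meromorphic function $g'$ on $V$,
arbitrarily close to $g$ on $U$, and a function $H_1\in\cP$ such that
\begin{enumerate}
\item $Z(H_1)$ is the set of poles of $g'$ outside $U$, and it contains $S$;
\item if $U\cap\partial V=\emptyset$, then $|H_1|>1$ on $\partial V$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D$ be the polar divisor of $g$. Since $\Gamma(V,\OO(D))$ is dense in
$\Gamma(U,\OO(D))$, Lemma \ref{open} allows us to assume that $g$ is meromorphic
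on $V$. It is non-constant, so it has finitely many critical points. By Lemma
\ref{peak}, choose $H_0\in\cP$ which vanishes on $S$ and at all poles and
critical points of $g$ outside $U$. If $U\cap\partial V=\emptyset$, choose it
with $|H_0|>1$ on $\partial V$. Put $P=Z(H_0)$.

For each $a\in P$, choose $\phi_a\in\Gamma(V,\OO([a]))$ with a pole at $a$. The
section $1$ of $\OO([a])$ has exactly one zero. So by Lemma \ref{rouche} there is
$R\in|K^\times|$ such that, for all $a\in P$ and all $\lambda\in K$ with
$|\lambda|>R$, the section $1-\phi_a/\lambda$ has at most one zero. Enlarge $R$
so that $|\phi_a|_U\le R$ for all $a\in P$, and put
$$A:=\{x\in V\setminus P:|\phi_a(x)|\le R\text{ for all }a\in P\}.$$
This is the preimage of a closed polydisc under
$(\phi_a)_a:V\to(\PP^1)^P$, so it is an affinoid domain. It contains $U$ and does
not meet $P$.

\begin{claim}
For every $c\in V(K)\setminus(A\cup P)$ there exists $H_c\in\cP$ with
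$Z(H_c)=P\cup\{c\}$.
\end{claim}
Indeed, choose $a\in P$ with $|\phi_a(c)|>R$. The function
$1-\phi_a/\phi_a(c)$ has a simple pole at $a$ and no other pole, and $c$ is its
only zero. On $U$ it is at distance less than $1$ from the constant $1$. Hence
$H_c=H_0^2\,(1-\phi_a/\phi_a(c))$ has the required properties.

Let us call a meromorphic function $f$ on $V$ \emph{prepared} if
\begin{enumerate}
\item[(a)] $f$ is noncritical on $A$;
\item[(b)] the set of poles of $f$ outside $U$ contains $P$, and it is the zero
set of an element of $\cP$.
\end{enumerate}
The function $f=g+\epsilon\sum_{a\in P}\phi_a$ is prepared for all sufficiently
small $\epsilon\in K^\times$. Indeed, $g$ is noncritical on $A$ because its
critical points lie in $P$, and the $\phi_a$ are analytic on $A$. So (a) follows
from Lemma \ref{open}. The poles of $f$ outside $U$ are exactly the points of
$P=Z(H_0)$, which gives (b). Note that $f$ tends to $g$ on $U$ as
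$\epsilon\to0$.

Now let $f$ be any prepared function, and suppose that it has a critical point
$c$. By (a) and (b) we have $c\notin A\cup P$. Every zero of $H_c$ is a pole of
$f$ or equals $c$, so Lemma \ref{twist} applies to the twist $f_N$ of $f$ by
$(f(c),H_c)$. For large $N$, the function $f_N$ satisfies (a) by assertion 3 of
that lemma. It satisfies (b) by assertion 1, since $\cP$ is closed under
multiplication. By assertion 2 we have $\crit(f_N)<\crit(f)$. Finally, $f_N$ is
as close to $f$ on $U$ as we wish.

After finitely many such steps we reach a prepared function $g'$ with
$\crit(g')=0$. Let $H_1$ be the element of $\cP$ given by (b). Multiplying $H_1$
by a high power of $H_0$ does not change its zero set, and it ensures
assertion 2.
\end{proof}

\section{Belyi's theorem for non-proper curves}
We now deduce an extension result for one-point Belyi functions and pass to the
limit along an exhaustion. Coverings of $\AAA^1$ are treated first, and then
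coverings of $\PP^1$.

\subsection{Coverings of the affine line}

\begin{prop}\label{extension}
Let $U$ be a nonempty Weierstrass domain in a connected affinoid curve $V$, and
let $S\subset V(K)\setminus U$ be finite. Let $F$ be a one-point Belyi function
on $U$, and let $0<\epsilon<1$ and $R>0$. Then there exists a one-point Belyi
function $F'$ on $V$ such that
\begin{enumerate}
\item $F'/F$ is analytic on $U$ and $|F'/F-1|_U\le\epsilon$;
\item $F'$ vanishes on $S$;
\item if $U\cap\partial V=\emptyset$, then $|F'|>R$ on $\partial V$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D$ be the divisor of $F$. Since $\Gamma(V,\OO(-D))$ is dense in
$\Gamma(U,\OO(-D))=F\,\OO(U)$, there exists $F_0\in\OO(V)$ such that $F_0/F$ is
analytic on $U$ and $|F_0/F-1|_U<1$. Add to $S$ the zeros of $F_0$ outside $U$.
Apply Proposition \ref{runge} to $1/F$, and let $g$ and $H_1$ be the resulting
functions. Then $Fg$ is analytic on $U$, and we may assume that
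$|Fg-1|_U\le\epsilon$. Put
$$H:=F_0\,g\,H_1^m$$
for a large integer $m$.

The function $F_0g$ is analytic on $U$ and satisfies $|F_0g-1|_U<1$. Its poles
lie in $Z(H_1)$. Hence $H\in\cP$ for large $m$. If
$U\cap\partial V=\emptyset$, we also take $m$ so large that $|H|>1$ on
$\partial V$. A zero of $H$ lies outside $U$, and it is a zero of $F_0$, of $H_1$
or of $g$. In the first two cases it is a pole of $g$. So Lemma \ref{twist}
applies to the twist $g_N=gH^{-N}$ of $g$ by $(0,H)$, and $g_N$ is noncritical
for large $N$. Its inverse
$$F':=H^N/g=F_0\,H_1^m\,H^{N-1}$$
is analytic on $V$, so it is a one-point Belyi function. It vanishes on
$S\subset Z(H_1)$. On $U$ we have $F'/F=H^N/(Fg)$, which gives assertion 1 for
large $N$ by Lemma \ref{peak}. Assertion 3 holds for large $N$ because $|H|>1$ on
the finite set $\partial V$.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a connected non-proper curve over $K$, and let $S\subset X(K)$ be a
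set which meets every affinoid domain in finitely many points.
\begin{enumerate}
\item There exists a non-constant $F\in\OO(X)$ which vanishes on $S$ and is
\'etale outside $Z(F)$.
\item If $X$ has no boundary, then $F$ can be chosen so that the preimage of
every disc in $\AAA^1$ is a disjoint union of finite covers of that disc. In
particular, $F:X\to\AAA^1$ is a branched covering which is branched only over
$0$.
\item Let $U$ be a nonempty Weierstrass domain in a member of an exhaustion of
$X$, disjoint from $S$, and let $F_0$ be a one-point Belyi function on $U$. Then
in 1 and 2 we can take $F/F_0$ arbitrarily close to $1$ in $\OO(U)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\{V_k\}_{k\ge1}$ be an exhaustion. A pair $(U,F_0)$ as in 3 always exists.
Indeed, take a point $x\in V_1(K)\setminus S$ and a function $F_0\in\OO(V_1)$
with $dF_0(x)\ne0$. Then take a Weierstrass domain containing $x$ which avoids
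the finitely many points of $S\cap V_1$ and zeros of $dF_0$. So we may assume
that $(U,F_0)$ is given. Put $V_0=U$. After passing to a subsequence we have
$V_0\subset V_1$, and in the situation of 2 we also have
$V_k\cap\partial V_{k+1}=\emptyset$ for all $k\ge0$.

We construct one-point Belyi functions $F_k$ on $V_k$ and numbers
$1>\epsilon_0>\epsilon_1>\cdots$ tending to $0$. Suppose that $F_k$ is given. By
Lemma \ref{open}, choose $\epsilon_k$ so small that $uF_k$ is a one-point Belyi
function whenever $|u-1|_{V_k}\le\epsilon_k$. By Proposition \ref{extension},
choose $F_{k+1}$ such that
$$|F_{k+1}/F_k-1|_{V_k}\le\epsilon_k$$
and such that $F_{k+1}$ vanishes on $S\cap(V_{k+1}\setminus V_k)$. In the
situation of 2, we also require that $|F_{k+1}|>k+1$ on $\partial V_{k+1}$.

The sequence $\{F_l\}_{l\ge k}$ converges in $\OO(V_k)$ for each $k$, so it
defines a function $F\in\OO(X)$. By the ultrametric inequality,
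$F|_{V_k}=u_kF_k$ with $|u_k-1|_{V_k}\le\epsilon_k$. Hence $F$ is a one-point
Belyi function on every $V_k$, and it vanishes on $S$. This proves 1 and 3. In
the situation of 2, we have $|F|=|F_k|>k$ on $\partial V_k$ for all $k\geq 1$. So
Lemma \ref{covering} applies to every open disc of finite radius, and the case of
a closed disc follows by restriction.
\end{proof}

\subsection{Coverings of the projective line}
The function in Theorem \ref{main} omits $\infty$, so it is not a branched
covering of $\PP^1$. The exact counterpart of the theorem of Bishop and Rempe is
the following.

\begin{thm}\label{projective}
Let $X$ be a connected non-proper curve over $K$ without boundary. Then there
exists a branched covering $g:X\to\PP^1$ which is branched only over $\infty$.
\end{thm}
\begin{proof}
Choose $V_0\subset V_1\subset\cdots$ and $F_0$ as in the proof of Theorem
\ref{main}, with $V_k\cap\partial V_{k+1}=\emptyset$. Put $g_0=1/F_0$. Let
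$\gamma_k=0$ for even $k$ and $\gamma_k=1$ for odd $k$. For $k\ge1$ we construct
a meromorphic function $g_k$ on $V_k$ such that
\begin{equation*}
g_k\text{ is noncritical on }V_k,\qquad
|g_k-\gamma_k|\le|p|\text{ on }\partial V_k.\tag{$*_k$}
\end{equation*}
Suppose that $g_k$ is given. Proposition \ref{runge} gives a noncritical $g'$ on
$V_{k+1}$ and a function $H_1\in\cP(V_{k+1},V_k)$. The zeros of $H_1$ are poles
of $g'$, and $|H_1|>1$ on $\partial V_{k+1}$. Let $g_{k+1}$ be the twist of $g'$
by $(\gamma_{k+1},H_1)$. By Lemma \ref{twist}, it satisfies $(*_{k+1})$ for large
$N$, and it can be taken arbitrarily close to $g_k$ on $V_k$.

Let $D_k$ be the polar divisor of $g_k$. By Lemma \ref{open}, there is a closed
ball $B_k$ of positive radius around $g_k$ in $\Gamma(V_k,\OO(D_k))$ all of whose
elements satisfy $(*_k)$. At each step, take $g_{k+1}$ so close to $g_k$ that,
for every $1\le j\le k$, its restriction to $V_j$ lies in $B_j$ and is within
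$1/k$ of $g_k$. Then the $g_k$ converge to a meromorphic function $g$ on $X$
which satisfies $(*_k)$ for every $k\ge1$. In particular $g:X\to\PP^1$ is \'etale
outside its poles.

Let $W_\gamma$ be the complement in $\PP^1$ of the closed disc of radius $|p|$
around $\gamma$. The open sets $W_0$ and $W_1$ cover $\PP^1$, and each of them is
disjoint from $g(\partial V_k)$ for infinitely many $k$. We conclude by Lemma
\ref{covering}.
\end{proof}

\begin{cor}\label{classification}
For a connected curve $X$ over $K$, the following are equivalent.
\begin{enumerate}
\item There is a non-constant morphism $X\to\PP^1$ which is \'etale outside the
preimage of $\{0,1,\infty\}$.
\item Either $X$ is not proper, or $X$ is the analytification of a projective
curve which can be defined over $\overline{\QQ}$.
\end{enumerate}
If these hold and $X$ has no boundary, the morphism can be chosen to be a
branched covering.
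\end{cor}
\begin{proof}
For proper $X$ this is Belyi's theorem combined with GAGA. For non-proper $X$ it
follows from Theorems \ref{main} and \ref{projective}.
\end{proof}

\section{Finite covers of discs}
In this section we construct Belyi maps of finite degree. Here the ground field
need not be algebraically closed. Let $k$ be any complete extension of $\QQ_p$,
with valuation ring $\OO_k$, and let $K$ be its completed algebraic closure.

\subsection{Affinoid curves}

\begin{lem}\label{disc}
Let $T\subset\OO_k$ be a nonempty finite set. Then there exists a finite morphism
$Q:\BBB_k\to\BBB_k$ which maps $T$ to $0$ and is branched only over $0$.
\end{lem}
For $T=\{0,1\}$ one can take $Q=t(t-1)^{p-1}$, whose remaining critical point
$1/p$ lies outside the disc.

\begin{proof}
We apply Lemma \ref{twist} on $V=\BBB_K$ to functions in $k(t)$. Only poles and
critical points in $\BBB_K$ are counted. Start with
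$$g=t+\epsilon^2\sum_{a\in T}\frac1{t-a},$$
where $\epsilon\in k^\times$ is small. The derivative of $g$ has at most $2\#T$
zeros. In the coordinate $s$ given by $t=a+\epsilon s$, it equals
$$1-\frac1{s^2}-\epsilon^2\sum_{b\in T\setminus\{a\}}\frac1{(a-b+\epsilon s)^2}.$$
By Hensel's lemma, this has a simple zero in $k$ near each of $s=1$ and $s=-1$.
Hence all critical points of $g$ are simple and $k$-rational.

Suppose that $g\in k(t)$ has only simple $k$-rational critical points, and let
$c$ be one of them. Let $g_N\in k(t)$ be the twist of $g$ by $(g(c),t-c)$. Then
$$(t-c)^N\frac{dg_N}{dt}=\frac{dg}{dt}-N\,\frac{g-g(c)}{t-c}.$$
By Hensel's lemma, for large $N$ the right hand side has a simple zero in $k$
near each critical point of $g$ other than $c$. By Lemma \ref{twist} we have
$\crit(g_N)\le\crit(g)-1$, so $g_N$ has no further critical points. Repeating
this step, we obtain a function $g\in k(t)$ which is noncritical on $\BBB_K$, and
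whose poles form a finite set $P$ with $T\subset P\subset\OO_k$.

Put $H_1=\prod_{a\in P}(t-a)$, which has Gauss norm $1$. Replace $g$ by its twist
by $(1,H_1/p)$. The new function $g$ is still noncritical and has the same set of
poles, and now $|g-1|<1$ for the Gauss norm. Choose $m\ge1$ such that
$H=gH_1^m$ is analytic on $\BBB_k$. The twist of $g$ by $(0,H)$ is noncritical
for large $N$, and its inverse
$$Q=H_1^mH^{N-1}=g^{N-1}H_1^{mN}$$
is analytic on $\BBB_k$. So $Q$ is a one-point Belyi function which vanishes on
$T$. Since $|Q-H_1^{mN}|<1$ and $H_1$ is monic of positive degree,
$Q:\BBB_k\to\BBB_k$ is finite by \cite{BGR}, Theorem 6.3.5/1.
\end{proof}

\begin{thm}\label{affinoid}
Let $V$ be an affinoid curve over $k$ and let $S$ be a finite set of rigid points
of $V$. Then there exists a finite morphism $V\to\BBB_k$ which maps $S$ to $0$
and is branched only over $0$.
\end{thm}
\begin{proof}
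By Noether normalization there is a finite morphism $h:V\to\BBB_k$. Since $k$ has
characteristic $0$, it has finitely many branch points. So there is a nonempty
finite Galois stable set $T\subset\OO_{\overline k}$ which contains these points
and $h(S)$.

We make $T$ rational by the first step of Belyi's algorithm \cite{Bel}. If
$T\not\subset k$, put $M=\prod_{b\in T\setminus k}(t-b)$. This is a monic
polynomial over $\OO_k$, so it defines a finite morphism $\BBB_k\to\BBB_k$.
Replace $h$ by $M\circ h$, and replace $T$ by the union of $M(T)$ with the images
of the critical points of $M$ in $\BBB_K$. We have $M(T)\subset k$, and $M$ has
fewer than $\#(T\setminus k)$ critical points. Thus $\#(T\setminus k)$ decreases.
After finitely many steps we have $T\subset\OO_k$. Then $Q\circ h$ has the
required properties, where $Q$ is given by Lemma \ref{disc}.
\end{proof}

\subsection{Wide open curves}
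A \emph{wide open curve} over $K$ is the complement, in a smooth connected
projective curve, of a nonempty finite union of disjoint closed discs isomorphic
to $\BBB_K$. It is connected. These curves correspond to the finite Riemann
surfaces in the conjecture of \cite{BR}.

\begin{cor}\label{wide}
Every wide open curve over $K$ is a finite cover of the open unit disc, branched
only over $0$.
\end{cor}
\begin{proof}
Write $X=C\setminus\bigcup_iD_i$, and choose a maximal open disc $D_i^-$ in each
$D_i$. Then $V=C\setminus\bigcup_iD_i^-$ is a compact connected curve which is
not proper, so it is affinoid by Theorem \ref{exhaustion}. The set $\partial V$
consists of the boundary points of the $D_i$, and $X$ is open and closed in
$V\setminus\partial V$.

Let $F:V\to\BBB_K$ be given by Theorem \ref{affinoid}, with a zero in $X$. Since
$F$ is finite, $F^{-1}(\partial\BBB_K)=\partial V$. The open unit disc $D$ is the
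connected component of $\BBB_K\setminus\partial\BBB_K$ which contains $0$. Hence
$F(X)\subset D$, and $X$ is open and closed in $F^{-1}(D)$. So $X\to D$ is
finite.
\end{proof}

\appendix
\section{Sharpness of the results}
The three-point coverings of Bishop and Rempe can be chosen with bounded local
degrees. We show that this is impossible in Theorem \ref{main}. In particular,
the branch point in that theorem cannot be removed. The growth estimate below is
of the same kind as those in \cite{BBE}.

\begin{prop}
Let $X$ be the analytification of a smooth connected affine curve over $K$ which
is not isomorphic to the affine line. Let $F:X\to\AAA^1$ be a branched covering
which is branched only over $0$. Then $F$ has zeros of arbitrarily large order.
\end{prop}
\begin{proof}
Suppose first that $F$ is algebraic. It has a pole at every puncture, since the
covering property would fail at a finite value taken at a puncture. So $F$
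extends to a cover of $\PP^1$ branched only over $0$ and $\infty$, and $X$ is the
preimage of $\AAA^1$. By the Riemann--Hurwitz formula $X\cong\AAA^1$, a
contradiction.

Hence $F$ has an essential singularity at some puncture. In a coordinate $z$ on
a punctured neighborhood $\{|z|\ge1\}$, write $F=\sum a_nz^n$, where $a_n\ne0$
for infinitely many $n>0$. The function $G=F/(z\,dF/dz)$ is analytic there. Its
zeros are simple, and they are exactly the zeros of $F$. Let $|\cdot|_r$ denote
the $r$-Gauss norm. Put $u(s)=\log|G|_{e^s}$, and let $\nu(s)$ be the right
derivative of $\log|F|_{e^s}$. Then $\nu(s)\to\infty$. For $r=e^s$ and
$\nu=\nu(s)>0$ we have
$$|z\,dF/dz|_r\ge|\nu|\,|a_\nu|r^\nu\ge|F|_r/\nu,$$
so $e^{u(s)}\le\nu(s)$.

Assume that all zeros of $F$ have order at most $m$. The slopes of
$\log|F|_{e^s}$ and of $u(s)$ increase by the numbers of zeros of $F$ and of $G$,
counted with multiplicity. So the right derivative of $u$ satisfies
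$u'\ge\nu/m-C$ for a constant $C$. For large $s$ this gives
$u'\ge\nu/(2m)\ge e^u/(2m)$, that is, $(e^{-u})'\le-1/(2m)$. This is impossible
because $e^{-u}$ is positive.
\end{proof}

\begin{rmk}
The hypothesis on the residue characteristic is also necessary. Over an
algebraically closed field of residue characteristic $0$, every connected finite
\'etale cover of a closed annulus is a Kummer cover (\cite{Ber2}, Theorem 6.3.5),
and so is again an annulus. A finite cover of a disc branched only over $0$
therefore has no point of positive genus. Thus Theorem \ref{affinoid} and
assertion 2 of Theorem \ref{main} fail there for every curve which has such a
point.
\end{rmk}

\end{document}
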